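\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\poly}{\mathrm{poly}}
\renewcommand{\hat}{\widehat}

\title{Nearly Matching Nisan's Generator for\\ Read-Once Branching Programs, in any Adaptive Order}
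\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nisan's pseudorandom generator (PRG) fools polynomial-size read-once branching programs (roBPs) with seed-length $O(\log^2 n)$, provided that the order of the variables is known. Forbes and Kelley achieved $O(\log^3 n)$ for a fixed but unknown order. Chen, Lyu, Tal, and Wu extended that bound to programs that choose the order adaptively.

We give an explicit PRG with seed-length $O(\log^2 n\cdot\log\log n)$ and inverse-polynomial error for all polynomial-size roBPs, adaptive ones included. For size $s\ge n$ and error $\eps$ the seed-length is $O(\log(s/\eps)\cdot\log n\cdot\log\log n)$, which is within a factor $O(\log\log n)$ of Nisan's bound for all $s$ and $\eps$. The main ingredient is a dimension reduction for products of matrices of linear forms. It assumes only that the partial products are bounded in mean square, and in particular it allows variables to be read many times.
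\end{abstract}

\section{Introduction}

A function $G:\{0,1\}^a\to\pmo^n$ is an $\eps$-error pseudorandom generator for a class of tests if every test $f$ in the class satisfies
\[
 \Big|\E_{y\in\{0,1\}^a}f(G(y))-\E_{x\in\pmo^n}f(x)\Big|\le\eps\;.
\]
We call $G$ explicit if it is computable in time $\poly(n,a)$. The tests that model small-space computation are read-once branching programs. For programs of size $s\ge n$ that read $x_1,\ldots,x_n$ in this order, Nisan~\cite{n92} obtained seed-length $O(\log(s/\eps)\log n)$; see also~\cite{inw94}. At polynomial size this remains the benchmark. (A recent preprint~\cite{o26} announces that $\mathsf{L}=\mathsf{BPL}$, a statement that does not by itself supply a generator.)

These constructions recycle randomness between an earlier and a later part of the input, so they must know which part is which. Indeed, Nisan's generator can be broken by permuting its output~\cite{t09}. Bogdanov, Papakonstantinou, and Wan~\cite{bpw11} gave the first nontrivial generator for an unknown order, and Impagliazzo, Meka, and Zuckerman~\cite{imz12} obtained seed-length $s^{1/2+o(1)}$. Bounds on Fourier growth then led to polylogarithmic seeds at constant width~\cite{rsv13,svw14,chrt18}.

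Forbes and Kelley~\cite{fk18}, building on Haramaty, Lee, and Viola~\cite{hlv18}, handled every width, with seed-length $O(\log(s/\eps)\log^2n)$. Chen, Lyu, Tal, and Wu~\cite{cltw23} showed that the same generator, with seed-length $O(\log^2(s/\eps)\log n)$, fools \emph{adaptive} programs, in which the next variable to be read depends on the current state. They also observed that adaptive programs of constant width can compute functions that need exponential width in every fixed order. To our knowledge these are the best published bounds. At polynomial size, both exceed Nisan's by a factor of $\log n$.

\section{Our Work}

We reduce this factor to $\log\log n$ in both models. Throughout, ``roBP'' refers to the general, adaptive model.

\begin{theorem}\label{main}
For all $s\ge n\ge4$ and $0<\eps<1/2$, there is an explicit $\eps$-error PRG for size-$s$ read-once branching programs on $n$ variables, with seed-length
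\[
 O\big(\log(s/\eps)\cdot\log n\cdot\log\log n\big)\;.
\]
\end{theorem}

A width-$w$ program has size at most $w(n+1)$, and read-once formulas of constant fan-in have polynomial-width programs in some order~\cite{bpw11}. Hence we get the following.

\begin{corollary}
There is an explicit $1/\poly(n)$-error PRG with seed-length $O(\log^2n\cdot\log\log n)$ for $\poly(n)$-width roBPs in any fixed or adaptive order, and for read-once formulas of constant fan-in.
\end{corollary}

\subsection{Our Techniques}

Let $k=\Theta(\log(s/\eps))$. The generator of~\cite{fk18} follows the iterated-restriction paradigm~\cite{aw89,gmrtv12}. In each of $O(\log n)$ rounds it fixes about half of the remaining variables using a $2k$-wise independent string, which costs $O(k\log n)$ bits. We keep the rounds, and we keep the idea from~\cite{fk18,cltw23} of stopping the Fourier expansion when the degree reaches $k$. What we change is the string, which will cost $O(k\log\log n)$ bits.

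The string only has to control the first two moments of the entries of a product $V(x)^i$ with $i\le k$, where $V(x)$ is a matrix of linear forms. We shrink the number of variables in such a product from $kR^2$ to $kR$ by hashing the variables into buckets and giving them pseudorandom signs. This costs $O(k)$ bits. After $O(\log\log n)$ such stages only $O(k)$ variables are left, and we choose these uniformly.

Gradual dimension reduction of this kind is due to Kane, Meka, and Nelson~\cite{kmn11} and Celis, Reingold, Segev, and Wieder~\cite{crsw13}. It was used for PRGs against commutative tests in~\cite{gmrtv12,gkm15}. Our contribution is to make it work for products of matrices. The obstacle is that $O(k)$ bits control only about $k/\log R$ hash collisions at a time, while a single term of the product may contain about $k$ of them. We show that terms with many collisions are small \emph{deterministically}, as soon as terms with few collisions behave as expected. Section~\ref{strategy} explains how.

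\subsection{The Remaining Gap}

The natural target is Nisan's bound $O(\log(s/\eps)\log n)$ itself, and we do not reach it. The extra factor is the number of stages in a round. Reusing the seeds of the stages across rounds would remove it. However, our analysis needs each seed to be independent of the product on which it acts, and that product depends on all earlier rounds.

\section{Preliminaries}

Logarithms are in base $2$, and $U$ is a uniform string. We make no attempt to optimize constants.

An roBP of size $s$ is a directed acyclic graph on $s$ nodes with a designated start node. Each sink is accepting or rejecting. Every other node $v$ has a label $t(v)\in[n]$ and moves to $v^+$ or $v^-$ according to $x_{t(v)}\in\pmo$. No directed path repeats a label.\footnote{Once unreachable nodes are deleted, this is the same as requiring that no input makes the program read a variable twice: any path from the start node, up to its first repeated label, is followed by some input.} Fixing some variables, and bypassing the nodes that read them, leaves an roBP of size at most $s$. We identify the function $f$ computed by an roBP with its multilinear extension, so that $f(0)=\E f(U)$.

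Most of our work concerns the following algebraic branching programs.

\begin{definition}
A \emph{chain} of length $k$ and width $N$ is a sequence $V_1,\ldots,V_k$ of $N\times N$ matrices whose entries are real homogeneous linear forms in $x\in\pmo^m$. A \emph{segment} is an entry of a product $V_aV_{a+1}\cdots V_b$ with $a\le b$, and its \emph{length} is $b-a+1$. The chain is \emph{$\Lambda$-bounded} if every segment $g$ has $\|g\|_2:=(\E\,g(U)^2)^{1/2}\le\Lambda$.
\end{definition}

There are at most $k^2N^2$ segments, and the degree of a segment is at most its length.

\subsection{Fourier Analysis}

We identify subsets of $[m]$ with vectors in $\F_2^m$, and write $\chi_\alpha(x)=\prod_{b\in\alpha}x_b$. Every $g:\pmo^m\to\mathbb{R}$ can be written as $\sum_\alpha\hat g(\alpha)\chi_\alpha$, and Parseval's identity says that $\|g\|_2^2=\sum_\alpha\hat g(\alpha)^2$. We use hypercontractivity in the following form.

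\begin{theorem}[{see \cite[Theorems 9.21 and 10.21]{od14}}]\label{hyper}
Let $Q$ be a polynomial of degree at most $a$ in independent $\pm1$ variables, and let $q\ge2$. If the variables are uniform, then $\|Q\|_q\le(q-1)^{a/2}\|Q\|_2$. If their means lie in $[-\frac12,\frac12]$, then $\|Q\|_q\le(2\sqrt q)^a\|Q\|_2$.
\end{theorem}

Together with H\"older's inequality, this shows that if $d\le4$ and $g_1,\ldots,g_d$ have degree at most $k$ and norm at most $2^k$, then
\begin{equation}\label{four}
 \|g_1\cdots g_d\|_2\le\prod_i\|g_i\|_8\le(7^{k/2}2^k)^4\le2^{10k}\;.
\end{equation}
We also need to read off coefficients from values.

\begin{proposition}\label{interp}
If a real polynomial in $a$ variables has degree at most $\ell\ge1$ in each variable, and has absolute value at most $1$ on $[-\frac12,\frac12]^a$, then its coefficients have absolute value at most $9^{a\ell}$.
\end{proposition}
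\begin{proof}
For $a=1$, Lagrange interpolation at $\ell+1$ equally spaced points bounds each coefficient by $\sum_{i=0}^\ell(3\ell/2)^\ell/(i!(\ell-i)!)\le(3e)^\ell$. In general, apply this to one variable at a time.
\end{proof}

\subsection{Pseudorandom Primitives}

A distribution $\sigma$ on $\pmo^m$ is \emph{$\delta$-biased} if $|\E\chi_\alpha(\sigma)|\le\delta$ for all $\alpha\ne0$. It can be sampled with $O(\log(m/\delta))$ bits~\cite{nn93}. Any $a$ of its coordinates take any given values with probability at most $2^{-a}+\delta$. A $k$-wise independent string in $\pmo^n$ can be sampled with $O(k\log n)$ bits~\cite{v12}.

When $m$ is a power of $4$, there is an explicit $8$-regular graph on $[m]$ whose nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$ (see~\cite[Theorem 8.2]{hlw06}). For $R\ge2$, a suitable power of this graph has degree $\Delta=R^{O(1)}$, a power of $2$, and nontrivial normalized eigenvalues of absolute value at most $1/R$.

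\section{The Generator}\label{generator}

Fix a power of four $k\ge\log n$ that exceeds a sufficiently large absolute constant. We build the generator in three steps.

\paragraph{One stage.}
Let $R$ be a power of two with $2^{24}\le R\le2^k$, and let $m=kR^2$. Put
\[
 j=\Big\lceil\frac{(4K+120)k}{\log R}\Big\rceil\;,\qquad
 J=2\cdot25^3\cdot3000^2\cdot j\;,\qquad
 M=4^kR^{4J}\;,
\]
where $K\ge2$ is an absolute constant chosen in the proof of Lemma~\ref{many}. Take the expander of degree $\Delta=R^{O(1)}$ on $[m]$, and fix an $R$-to-one map $\pi:[m]\to[kR]$. An \emph{$R$-stage} is a pair of independent random objects $(h,\sigma)$:
\begin{itemize}
\item Draw $y\in[\Delta]^m$ as a $\Delta^{-2j}$-biased string of $m\log\Delta$ bits. Define $h:[m]\to[kR]$ by letting $h(b)$ be the image under $\pi$ of the $y_b$-th neighbor of $b$.
\item Draw $\sigma\in\pmo^m$ from a $(2^{-20k}/M)$-biased distribution.
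\end{itemize}
Since $J\log R=O(k)$, a stage costs $O(k)$ bits. It stretches $v\in\pmo^{kR}$ to the string $\sigma\cdot v_h\in\pmo^{m}$ whose $b$-th coordinate is $\sigma_bv_{h(b)}$.

\begin{lemma}\label{stage}
For every $2^k$-bounded chain of length $k$ and width at most $2^k$ in $kR^2$ variables, there is an event $\cG$, determined by the $R$-stage $(h,\sigma)$, with $\Pr[\cG]\ge1-2^{-k}$ and the following property. If $\Psi$ is a segment or the square of a segment, then for uniform $v$,
\[
 \Big|\E_{h,\sigma}\big[\one_\cG\cdot\E_v\Psi(\sigma\cdot v_h)\big]-\E\Psi(U)\Big|\le2^{-k}\;.
\]
\end{lemma}

\paragraph{One round.}
Let $R_0=2^{24}$ and $R_{i+1}=R_i^2$, and let $L\ge0$ be least with $kR_L\ge n$. Then $L=O(\log\log n)$, and $R_i\le2^k$ for $i<L$. Start from a uniform string of length $kR_0$, and stretch it by independent $R_0$-, $R_1$-, \ldots, $R_{L-1}$-stages. Let $D$ be the first $n$ coordinates of the result. Independently, let $T\subseteq[n]$ be the set of $+1$ coordinates of a $2^{-k}$-biased string. The pair $(D,T)$ costs $O(k\log\log n)$ bits.

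\paragraph{All rounds.}
Let $r=2\lceil\log n\rceil+2$, and let $(D_1,T_1),\ldots,(D_r,T_r)$ be independent copies of $(D,T)$. Let $G_0$ be a $k$-wise independent string, independent of these. Define $G_i$ to agree with $D_i$ on $T_i$ and with $G_{i-1}$ elsewhere.

\begin{lemma}\label{fools}
If $2s\le2^{k/10}$, then $G_r$ fools every roBP of size $s$ with error at most $r2^{-k/8}+2^{-k}$.
\end{lemma}

Sampling $G_r$ takes $O(k\log n\log\log n)$ bits and polynomial time. Theorem~\ref{main} follows by taking $k$ to be a sufficiently large $\Theta(\log(s/\eps))$.

\section{Proof Strategy}\label{strategy}

The deduction of Lemma~\ref{fools} from Lemma~\ref{stage} is short, so we concentrate here on a single stage. Averaging over $v$ gives
\[
 \E_v\Psi(\sigma\cdot v_h)=\sum_\gamma\hat\Psi(\gamma)\chi_\gamma(\sigma)\;,
\]
where $\gamma$ ranges over the sets that meet every bucket of $h$ an even number of times. The term $\gamma=0$ is $\E\Psi(U)$. Nonzero terms with $|\gamma|\le2J$ nearly vanish in expectation over $\sigma$. The problem is the larger $\gamma$, about which $\sigma$ promises nothing.

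A large $\gamma$ consists of many colliding pairs, and the two members of a pair may come from distant factors of the product. We cut the product into at most $25$ short pieces, and group the pieces into blocks of one or two. By H\"older's inequality and hypercontractivity, the contribution of the large $\gamma$ is at most $2^{O(k)}$ times a product of norms, one per block. The squared norm of a block is a sum of the same kind, over at most four pieces of smaller total length. So we may induct on the length.

Suppose we know inductively that sums with many collisions are at most $2^{-Kk}$. A block with many internal collisions then has norm about $2^{-Kk/2}$, so one such block, or even two, would not close the induction. We choose the cuts so that \emph{three disjoint} blocks have many collisions. This gives
\[
 2^{O(k)}\cdot2^{-3Kk/2}\le2^{-Kk}
\]
once $K$ is a large constant. The bound therefore does not deteriorate, however deep the induction goes.

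Two devices make this precise. \emph{Profiles} record just enough about a term to count collisions within and between pieces. A \emph{signed partition of unity} lets the cuts depend on the term while keeping the number of pieces constant.

\section{Proof of Lemma~\ref{fools}}

We first compose the stages.

\begin{lemma}\label{chain}
For every $2^{k/10}$-bounded chain of length $k$ and width at most $2^{k/10}$ in $n$ variables, there is an event $\cE$, determined by the seed of $D$, with $\Pr[\cE]\ge1-2^{-k/2}$, such that every segment $g$ satisfies
\[
 \big|\E[\one_\cE\, g(D)]-\E g(U)\big|\le2^{-k/2}
 \qquad\text{and}\qquad
 \E[\one_\cE\, g(D)^2]\le\|g\|_2^2+2^{-k/2}\;.
\]
\end{lemma}
\begin{proof}
Regard the chain as having $kR_L$ variables, and reveal the stages from the largest to the smallest. Substituting the first $i$ revealed stages gives a chain in $kR_{L-i}$ variables, with a segment $g_i$ corresponding to each $g=g_0$.

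Let $\cE_0$ be the sure event. Let $\cE_{i+1}'$ be the event that $\cE_i$ holds and that the next stage satisfies the event $\cG$ of Lemma~\ref{stage} for the $i$-th chain. Let $\cE_{i+1}$ require in addition that the new chain is $2^k$-bounded. Thus Lemma~\ref{stage} applies on $\cE_i$, and
\[
 \E\big[\one_{\cE'_{i+1}}\|g_{i+1}\|_2^2\big]\le\E\big[\one_{\cE_i}\|g_i\|_2^2\big]+2^{-k}\;.
\]
As $L\le k$, induction bounds the left side by $\|g\|_2^2+k2^{-k}\le2\cdot2^{k/5}$. By Markov's inequality and a union bound over the segments,
\[
 \Pr[\cE'_{i+1}\setminus\cE_{i+1}]\le k^22^{k/5}\cdot2\cdot2^{k/5}\cdot2^{-2k}\le2^{-3k/2}\;.
\]
By Lemma~\ref{stage} and Cauchy--Schwarz, using $|\hat g_{i+1}(0)|\le\|g_{i+1}\|_2$,
\[
 \big|\E[\one_{\cE_{i+1}}\hat g_{i+1}(0)]-\E[\one_{\cE_i}\hat g_i(0)]\big|
 \le2^{-k}+\big(2^{-3k/2}\cdot2\cdot2^{k/5}\big)^{1/2}\;.
\]
Also $\Pr[\cE_i\setminus\cE_{i+1}]\le2^{-k}+2^{-3k/2}$. Take $\cE=\cE_L$ and sum over $i$. The result follows because $g(D)$ is $g_L$ evaluated at a uniform string that is independent of the stages.
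\end{proof}

Next we extract a chain from a program. This is a matrix form of the decompositions in~\cite{fk18,cltw23}.

\begin{proposition}\label{expand}
Let $f$ be an roBP of size $s$ with start node $u$, and let $f_v$ be the function computed from node $v$. There is an $s\times s$ matrix $V(x)$ of homogeneous linear forms such that every entry of $V(x)^i$ is a multilinear homogeneous polynomial of degree $i$ and norm at most $2s$, and
\[
 f(x)=f(0)+\sum_{i=1}^{k-1}\sum_v\big(V(x)^i\big)_{uv}f_v(0)+\sum_v\big(V(x)^k\big)_{uv}f_v(x)\;.
\]
\end{proposition}
\begin{proof}
Let $A$ and $A'(x)$ be the matrices whose $v$-th rows are $\frac12(e_{v^+}+e_{v^-})$ and $\frac12x_{t(v)}(e_{v^+}-e_{v^-})$, with zero rows at the sinks. Since the graph is acyclic, $P(x)=(I-A-A'(x))^{-1}=\sum_{i\ge0}(A+A'(x))^i$ is a finite sum. Its $(v,v')$ entry is the sum, over paths from $v$ to $v'$, of a product of factors $(1\pm x_t)/2$ with distinct $t$. This entry is therefore multilinear, and on $\pmo^n$ it indicates whether the computation from $v$ visits $v'$.

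Put $V(x)=P(0)A'(x)$. Then $P(x)=P(0)+V(x)P(x)$, so for every $a$,
\[
 P(x)=\sum_{i<a}V(x)^iP(0)+V(x)^aP(x)\;.
\]
Taking $a=k$ and multiplying by the indicator vector of the accepting sinks gives the formula for $f$. The same identity shows that $V(x)^iP(0)$ is the degree-$i$ part of $P(x)$. Its entries are thus multilinear, and have norm at most $1$ by Parseval. Finally, $V(x)^i=V(x)^iP(0)(I-A)$, and each column of $I-A$ has $\ell_1$ norm at most $2s$.
\end{proof}

Write $x_T$ for the vector that agrees with $x$ on $T$ and is zero elsewhere. By multilinearity, $f(D_T)$ is the acceptance probability when the variables in $T$ are set by $D$ and the others are uniform.

\begin{lemma}\label{round}
If $f$ is an roBP of size $s$ and $2s\le2^{k/10}$, then $|\E_{D,T}f(D_T)-f(0)|\le2^{-k/8}$.
\end{lemma}
\begin{proof}
Fix $T$, and consider the chain consisting of $k$ copies of $V(x_T)$. Its segments arise from the entries of $V(x)^i$ by deleting the monomials not contained in $T$. Hence they have mean zero and norm at most $2s$. Let $g_{v,T}$ be the $(u,v)$ entry of $V(x_T)^k$. All the $f_v$ take values in $[0,1]$ on $[-1,1]^n$, so Proposition~\ref{expand} and Lemma~\ref{chain} give
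\[
 |\E_Df(D_T)-f(0)|\le2^{-k/2}+ks2^{-k/2}+\sum_v\big(\|g_{v,T}\|_2^2+2^{-k/2}\big)^{1/2}\;.
\]
The first term here accounts for the complement of $\cE$. A monomial of degree $k$ lies in $T$ with probability at most $2^{1-k}$, so $\E_T\|g_{v,T}\|_2^2\le2^{1-k}(2s)^2\le2^{-k/2}$. By Jensen's inequality, the average of the last sum over $T$ is at most $\sqrt2\,s2^{-k/4}$. The total is at most $2^{-k/8}$.
\end{proof}

\subsection{Proof of Lemma~\ref{fools}}

\begin{proof}
Define $G_i'$ like $G_i$, but starting from $G_0'=U$. For fixed $(D_i,T_i)$, the value $f(G'_i)$ is an roBP of size at most $s$ evaluated at $G'_{i-1}$. By Lemma~\ref{round} and induction, $G'_i$ fools all such programs with error $i2^{-k/8}$.

Now fix all the pairs $(D_i,T_i)$. If fewer than $k$ positions lie outside $\bigcup_iT_i$, then $G_r$ and $G'_r$ have the same distribution. A given set of $k$ positions misses one $T_i$ with probability at most $2^{1-k}$. So this condition fails with probability at most $n^k2^{-(k-1)r}\le2^{-k}$.
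\end{proof}

\section{Proof of Lemma~\ref{stage}}

Fix a chain as in the lemma, and keep the notation of an $R$-stage. The \emph{buckets} are the preimages of points under $h$. For $\alpha\subseteq[m]$, let $h_*\alpha\subseteq[kR]$ index the buckets that contain an odd number of elements of $\alpha$. The map $h_*$ is $\F_2$-linear, and $\chi_\alpha(\sigma\cdot v_h)=\chi_\alpha(\sigma)\chi_{h_*\alpha}(v)$. Define the \emph{collision number}
\[
 c(\alpha)=\frac{|\alpha|-|h_*\alpha|}2=\sum_{u\in[kR]}\Big\lfloor\frac{|\alpha\cap h^{-1}(u)|}2\Big\rfloor\;.
\]
It is the largest number of disjoint pairs in $\alpha$ that each lie within a bucket. The next two statements are all that we need about the distributions of $h$ and $\sigma$.

\begin{lemma}\label{hash}
If $|\alpha|\le4k$, then $\Pr_h[c(\alpha)\ge j]\le2^{-(2K+60)k}$.
\end{lemma}
\begin{proof}
Let $p_b\in\mathbb{R}^{kR}$ be the distribution that $h(b)$ would have if $y_b$ were uniform. The vector $\sum_{b\in\alpha}p_b$ is obtained from the indicator of $\alpha$ by taking one step on the expander and then summing over the fibers of $\pi$. Separating the constant component from its orthogonal complement gives
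\[
 \mu:=\sum_{b,b'\in\alpha}\langle p_b,p_{b'}\rangle\le\frac{|\alpha|^2}{kR}+R\cdot\frac{|\alpha|}{R^2}\le\frac{20k}R\;.
\]
Any $2j$ coordinates of $y$ take given values with at most twice the uniform probability. A union bound over collections of $j$ disjoint pairs therefore bounds the probability by
\[
 \frac{2\mu^j}{j!}\le2\Big(\frac{20e\log R}R\Big)^j\le R^{-j/2}\le2^{-(2K+60)k}\;,
\]
where we used $j\ge k/\log R$ and $R\ge2^{24}$.
\end{proof}

The number of sets $\gamma\subseteq[m]$ with $|\gamma|\le2J$ is at most $(1+R^{-2})^mR^{4J}\le M$. Hence, if $Z=\sum_{|\gamma|\le2J}a_\gamma\chi_\gamma(\sigma)$, the bias of $\sigma$ and Cauchy--Schwarz give
\begin{equation}\label{signs}
 \E_\sigma Z^2\le2\sum_\gamma a_\gamma^2
 \qquad\text{and}\qquad
 |\E_\sigma Z-a_0|\le2^{-20k}\Big(\sum_\gamma a_\gamma^2\Big)^{1/2}\;.
\end{equation}

We now define the sums on which we induct.

\begin{definition}
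For a tuple $\ba=(\alpha_1,\ldots,\alpha_d)$ in $\F_2^m$ and $S\subseteq[d]$, let $\alpha_S=\sum_{i\in S}\alpha_i$. The \emph{profile} of $\ba$ is the list of pairs $(|\alpha_S|,|h_*\alpha_S|)$, indexed by the nonempty $S\subseteq[d]$. A profile $p$ determines the numbers $c_p(S):=c(\alpha_S)$. It is \emph{closed} if $|h_*\alpha_{[d]}|=0$, and \emph{heavy} if $c_p(S)\ge j$ for some $S$. For a list of segments $\bg=(g_1,\ldots,g_d)$, put
\[
 \Phi(\bg,p)=\sum_{\ba\text{ of profile }p}\chi_{\alpha_{[d]}}(\sigma)\prod_{i=1}^d\hat g_i(\alpha_i)\;.
\]
\end{definition}

The segments in a list may overlap or repeat. If their total length is $\ell$, then $\Phi(\bg,p)=0$ unless all entries of $p$ are at most $\ell$. We consider only such profiles, of which there are at most $(\ell+1)^{2^{d+1}}$. For a closed profile, $|\alpha_{[d]}|=2c_p([d])$.

Our goal is to show, for all lists $\bg$ of $d\le4$ segments and all closed profiles $p$, that
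\begin{equation}\label{goal}
 |\Phi(\bg,p)|\le2^{30k}\;,\qquad\text{and}\qquad|\Phi(\bg,p)|\le2^{-Kk}\ \text{ if $p$ is heavy.}
\end{equation}
Let $\cG$ be the event that \eqref{goal} holds for those pairs $(\bg,p)$ that have $c_p([d])\le J$.

\begin{lemma}\label{few}
$\Pr[\cG]\ge1-2^{-30k}$.
\end{lemma}
\begin{proof}
Fix such a pair $(\bg,p)$. Let $\omega(\ba)=\prod_i|\hat g_i(\alpha_i)|$, and let $\omega_\gamma$ be the sum of $\omega(\ba)$ over all $\ba$ with $\alpha_{[d]}=\gamma$. The $\omega_\gamma$ are the Fourier coefficients of $\prod_i\tilde g_i$, where $\tilde g_i=\sum_\alpha|\hat g_i(\alpha)|\chi_\alpha$ has the same degree and norm as $g_i$. So $\sum_\gamma\omega_\gamma^2\le2^{20k}$ by \eqref{four}.

For fixed $h$ we can write $\Phi(\bg,p)=\sum_{|\gamma|\le2J}a_\gamma\chi_\gamma(\sigma)$, where
\[
 a_\gamma^2\le\omega_\gamma\sum_{\ba:\,\alpha_{[d]}=\gamma}\omega(\ba)\,\one[\ba\text{ has profile }p]\;.
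\]
Apply \eqref{signs} and average over $h$. This gives $\E\,\Phi(\bg,p)^2\le2\cdot2^{20k}$. If $p$ is heavy, Lemma~\ref{hash} multiplies this bound by $2^{-(2K+60)k}$. In either case, \eqref{goal} fails with probability at most $2\cdot2^{-40k}$ by Markov's inequality. There are at most $4(k^22^{2k})^4(4k+1)^{32}\le2^{9k}$ pairs $(\bg,p)$.
\end{proof}

The next three lemmas involve no randomness in $h$ and $\sigma$, which we regard as fixed. The first bounds a sum over many segments by sums over blocks of them.

\begin{lemma}\label{blocks}
There is an absolute constant $C_1$ with the following property. Let $\bw$ be a list of $d\le25$ segments of total length $\ell$, let $q$ be a closed profile, and let $[d]$ be partitioned into blocks. For a block $B$, let $\bw_B\bw_B$ denote the sublist indexed by $B$, written twice. Put
\[
 E_B=\sum_{p}|\Phi(\bw_B\bw_B,p)|\;,
\]
where $p$ ranges over the closed profiles whose restriction to the first half is $q|_B$. Then
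\[
 |\Phi(\bw,q)|\le C_1^\ell\prod_BE_B^{1/2}\;.
\]
\end{lemma}
\begin{proof}
For each nonempty $S\subseteq[d]$, take parameters $\rho_S,\theta_S\in[-\frac12,\frac12]$, with $\theta_{[d]}=0$. Let $\xi_S\in\pmo^m$ and $\zeta_S\in\pmo^{kR}$ be random vectors whose coordinates have means $\rho_S$ and $\theta_S$ respectively, all coordinates being independent. For a block $B$, define
\[
 Q_B=\sum_{(\alpha_i)_{i\in B}\text{ of profile }q|_B}\ \prod_{i\in B}\Big(\hat w_i(\alpha_i)\chi_{\alpha_i}(\sigma)\prod_{S\ni i}\chi_{\alpha_i}(\xi_S)\chi_{h_*\alpha_i}(\zeta_S)\Big)\;.
\]
In $\E\prod_BQ_B$, averaging over the $\xi_S$ and $\zeta_S$ gives the tuple $\ba$ the factor
\[
 \prod_S\rho_S^{|\alpha_S|}\theta_S^{|h_*\alpha_S|}\;.
\]
This factor vanishes unless the profile of $\ba$ is closed, and distinct closed profiles give distinct monomials. So $\E\prod_BQ_B$ is a polynomial in fewer than $2^{26}$ parameters, of degree at most $\ell$ in each, and $\Phi(\bw,q)$ is one of its coefficients. Each $Q_B$ has degree at most $2^{26}\ell$ in the random coordinates. By Proposition~\ref{interp}, H\"older's inequality, and Theorem~\ref{hyper},
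\[
 |\Phi(\bw,q)|\le9^{2^{26}\ell}\max_{\rho,\theta}\prod_B\|Q_B\|_{25}\le C_1^\ell\max_{\rho,\theta}\prod_B\|Q_B\|_2\;.
\]

It remains to expand $\E Q_B^2$ as a sum over pairs $(\ba,\ba')$ of tuples of profile $q|_B$. Averaging gives such a pair the factor
\[
 \prod_S\rho_S^{|\alpha_{S\cap B}+\alpha'_{S\cap B}|}\,\theta_S^{|h_*(\alpha_{S\cap B}+\alpha'_{S\cap B})|}\;.
\]
This factor depends only on the profile of the concatenation $(\ba,\ba')$, and has absolute value at most $1$. Because $\theta_{[d]}=0$, it vanishes unless that profile is closed. Hence $\E Q_B^2\le E_B$.
\end{proof}

We now choose the cuts. For a word $\bb\in[m]^\ell$ and a set of positions $S\subseteq[\ell]$, let $\beta_S\subseteq[m]$ be the set of letters that occur an odd number of times at the positions in $S$. Abbreviate $c(S)=c(\beta_S)$. Then $c(\emptyset)=0$, and adding one position to $S$ changes $c(S)$ by at most $1$. For pairwise disjoint sets $S_1,\ldots,S_a$ we have
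\begin{equation}\label{pigeon}
 c(S_1\cup\cdots\cup S_a)\le2a^3\max_{i\le i'}c(S_i\cup S_{i'})\;.
\end{equation}
To see this, consider one bucket, and let $\nu$ be its largest contribution to any $c(S_i\cup S_{i'})$ with $i\le i'$. If $\nu=0$, then each $\beta_{S_i}$ has at most one letter in the bucket, and all these letters coincide, so the bucket contributes $0$ to the left side. If $\nu\ge1$, then each $\beta_{S_i}$ has at most $2\nu+1\le3\nu$ letters in the bucket, so it contributes at most $3a\nu/2$. Now bound $\nu$ by the sum of the contributions over the at most $a^2$ pairs $i\le i'$, and sum over the buckets.

The function $c$ is not monotone. We could cut at the first position where it reaches a threshold, but that choice would depend on every prefix of the word. Instead we sum, with signs, over all positions where it crosses the threshold.

\begin{lemma}\label{cuts}
For $\bz\in\{0,\ldots,\ell\}^6$, consider the partition of $[\ell]$ into intervals obtained by cutting after the positions $z_i-1$ and $z_i$, for $i=1,\ldots,6$. There are functions $\phi_\bz$ with values in $\{0,\pm1\}$, defined on the words $\bb$ with $c([\ell])\ge J$, such that:
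\begin{enumerate}
\item $\sum_\bz\phi_\bz(\bb)=1$.
\item $\phi_\bz(\bb)$ is determined by the values of $c$ on unions of the intervals.
\item If $\phi_\bz(\bb)\ne0$, then three pairwise disjoint unions of the intervals each have $c\ge2\cdot25^3j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\psi:\{0,\ldots,\ell\}\to\mathbb{Z}$ moves in steps of at most $1$, and that $\psi(0)<\tau\le\psi(\ell)$ for an integer $\tau$. A \emph{crossing} is a position $z$ with $\{\psi(z-1),\psi(z)\}=\{\tau-1,\tau\}$, and its sign is $\psi(z)-\psi(z-1)$. By telescoping, the signs of all crossings sum to $1$. A \emph{search} selects any crossing $z$, and returns whichever of $z-1$ and $z$ has $\psi=\tau$.

Given a set $S$ with $c(S)\ge3000\tau$, where $\tau\ge1$, we use at most three searches to find two disjoint subsets of $S$ with $c\ge\tau$. Below, to ``split'' a set is to search for a position $x$ and divide the set into its elements up to $x$ and its elements after $x$.
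\begin{enumerate}
\item[(a)] Split $S$ into $X,Y$ so that $c(X)=\tau$. If $c(Y)\ge\tau$, output $X$ and $Y$.

\item[(b)] Otherwise $c(Y)<\tau$. Split $X$ into $X_1,X_2$ so that $\max\{c(X_1),c(X_1\cup Y)\}=55\tau$. This maximum starts at $c(Y)$ and ends at no less than $c(S)$, so the search is valid. Apply \eqref{pigeon} to $X_1,X_2,Y$. Since $3000>54\cdot55$, we get $\max\{c(X_2),c(X_2\cup Y)\}\ge55\tau$ as well. If $c(X_i)\ge\tau$ for some $i$, output $X_i$ together with one of $X_{3-i}$ and $X_{3-i}\cup Y$ that has $c\ge55\tau$.

\item[(c)] Otherwise $c(X_i)<\tau$ and $c(X_i\cup Y)\ge55\tau$ for both $i$. Split $Y$ into $Y_1,Y_2$ so that
\[
 \max\{c(Y_1),c(X_1\cup Y_1),c(X_2\cup Y_1)\}=\tau\;.
\]
This maximum starts below $\tau$ and ends at no less than $55\tau$, so the search is again valid. Applying \eqref{pigeon} to $X_i,Y_1,Y_2$ shows that $\max\{c(Y_2),c(X_i\cup Y_2)\}>\tau$ for both $i$. The maximum in the display is attained by a subset of $X_i\cup Y_1$ for some $i$. Output that set together with one of $Y_2$ and $X_{3-i}\cup Y_2$ that has $c>\tau$.
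\end{enumerate}
Break all ties by a fixed rule. The procedure succeeds whichever crossings are selected.

Let $\tau_0=2\cdot25^3j$, so that $J=3000^2\tau_0$. Run the procedure on $[\ell]$ with $\tau=3000\tau_0$, and then on its first output with $\tau=\tau_0$. This produces three disjoint sets with $c\ge\tau_0$, using at most six searches.

If $\bz$ lists the crossings selected in a complete run, padded with zeros, let $\phi_\bz(\bb)$ be the product of their signs. Otherwise let $\phi_\bz(\bb)=0$. Summing over the choices, from the last search to the first, proves item~1. To compute $\phi_\bz(\bb)$ we simulate the run, checking at each search that $z_i$ is a crossing. Every set examined or output in this simulation is a union of the intervals, which proves items~2 and~3.
\end{proof}

We can now prove the main technical lemma.

\begin{lemma}\label{many}
On the event $\cG$, the bounds \eqref{goal} hold for every list $\bg$ of $d\le4$ segments and every closed profile $p$.
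\end{lemma}
\begin{proof}
We induct on the total length $\ell\le4k$ of $\bg$. If $c_p([d])\le J$, the claim holds by the definition of $\cG$. So suppose that $c_p([d])>J$, which forces $\ell>2J$. It suffices to show that $|\Phi(\bg,p)|\le2^{-Kk}$.

Lay the segments side by side on the positions $[\ell]$, so that $g_i$ occupies an interval $I_i$. Expanding every linear form writes $\prod_ig_i$ as $\sum_{\bb\in[m]^\ell}a(\bb)\,x_{b_1}\cdots x_{b_\ell}$. Here $a(\bb)$ is the product over $i$ of the coefficient of the subword $\bb|_{I_i}$ in the expansion of $g_i$. The Fourier coefficient of a segment at $\alpha$ is the sum of the coefficients of those words whose letters of odd multiplicity form $\alpha$. Therefore
\[
 \Phi(\bg,p)=\sum_\bb a(\bb)\,\chi_{\beta_{[\ell]}}(\sigma)\,\one\big[(\beta_{I_1},\ldots,\beta_{I_d})\text{ has profile }p\big]\;.
\]
Every word that contributes has $c([\ell])>J$, so we may insert the factor $1=\sum_\bz\phi_\bz(\bb)$.

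Fix $\bz$. Refine the partition of Lemma~\ref{cuts} by cutting between the intervals $I_i$, and after each multiple of $\lfloor\ell/5\rfloor$. There are at most $12+3+9$ cuts in all. So the resulting partition $\cP$ has at most $25$ parts, each of length at most $\ell/5$ and contained in one $I_i$. Both $\phi_\bz(\bb)$ and the indicator above are functions of the profile $q$ of $(\beta_P)_{P\in\cP}$.

Fixing the matrix index at each cut inside an $I_i$ turns $\bg$ into a list $\bw$ of segments, one for each part of $\cP$. There are at most $2^{24k}$ ways to do this, and $a(\bb)$ is the sum of the corresponding coefficients for these lists. Altogether, $\Phi(\bg,p)$ is a sum of at most
\[
 (\ell+1)^6\cdot(\ell+1)^{2^{26}}\cdot2^{24k}
\]
terms $\pm\Phi(\bw,q)$. In each term $q$ is closed, and by item~3 of Lemma~\ref{cuts} three disjoint sets of parts have $c_q\ge2\cdot25^3j$. By \eqref{pigeon}, each of these sets contains a block $B$ of one or two parts with $c_q(B)\ge j$.

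Apply Lemma~\ref{blocks} with these three blocks, and with every other part as a block by itself. Each list $\bw_B\bw_B$ has at most four segments, of total length at most $4\ell/5$. The induction hypothesis therefore gives $E_B\le(\ell+1)^{32}2^{30k}$ for every block. For the three chosen blocks, every profile in the sum $E_B$ is heavy, so $E_B\le(\ell+1)^{32}2^{-Kk}$. Since $\ell\le4k$, we conclude that
\[
 |\Phi(\bg,p)|\le2^{C_2k}\cdot2^{-3Kk/2}\;,
\]
where $C_2\ge1$ is an absolute constant that does not depend on $K$. Choosing $K=2C_2$ completes the induction.
\end{proof}

\subsection{Proof of Lemma~\ref{stage}}

\begin{proof}
Let $\Psi$ be the product of the list $\bg=(g)$ or $\bg=(g,g)$, and let $d\le2$ be the size of this list. By \eqref{four}, $\|\Psi\|_2\le2^{10k}$. Write
\[
 \E_v\Psi(\sigma\cdot v_h)=\sum_{\gamma:\,h_*\gamma=0}\hat\Psi(\gamma)\chi_\gamma(\sigma)=\E\Psi(U)+Z_{\mathrm{low}}+Z_{\mathrm{high}}\;,
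\]
where $Z_{\mathrm{low}}$ collects the terms with $0<|\gamma|\le2J$, and $Z_{\mathrm{high}}$ those with $|\gamma|>2J$.

The term $Z_{\mathrm{high}}$ is the sum of $\Phi(\bg,p)$ over the closed profiles with $c_p([d])>J$, all of which are heavy. By Lemma~\ref{many}, $|Z_{\mathrm{high}}|\le(2k+1)^82^{-Kk}$ on $\cG$.

By \eqref{signs}, applied for each fixed $h$, we have $|\E Z_{\mathrm{low}}|\le2^{-10k}$ and $\E Z_{\mathrm{low}}^2\le2\cdot2^{20k}$. Lemma~\ref{few} and Cauchy--Schwarz then give $|\E[\one_\cG Z_{\mathrm{low}}]|\le2^{-10k}+\sqrt2\cdot2^{-5k}$.

Finally, $(1-\Pr[\cG])\,|\E\Psi(U)|\le2^{-20k}$. As $K\ge2$, these three errors sum to at most $2^{-k}$.
\end{proof}

\end{document}
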